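\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}\renewcommand{\P}{\mathbf P}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}
\title[Unramified cohomology of threefolds]{The third unramified cohomology group of a threefold over $\overline{\F}_p$ is zero}
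\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For coefficients prime to $p$, statements like the one in the title were known for special threefolds, or under the Tate conjecture. We prove it for all smooth projective threefolds. It follows that, on any smooth projective variety over $\overline{\F}_p$, the integral $\ell$-adic cycle map on one-cycles has torsion-free cokernel. C.~Schoen (1998) had obtained this from the Tate conjecture for all surfaces. The local-global principle for zero-cycles which Colliot-Th\'el\`ene and Szamuely (2010) derived from his theorem thus becomes unconditional. The proof represents an unramified class by a matrix on the product of a surface and a nodal cubic, smooths the cubic, and reduces to elliptic curves of analytic rank one.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraic closure of $\F_p$ and $\ell\neq p$ a prime. A Galois cohomology class of the function field of a smooth variety is called unramified if all its residues at points of codimension one vanish. We show (Theorem \ref{main}):

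\smallskip
{\it For every smooth projective threefold $X$ over $k$, one has $H^3_{\nr}(X,\Q_\ell/\Z_\ell(2))=0$.}
\smallskip

This has consequences in all dimensions (Corollaries \ref{cycles}, \ref{tate} and \ref{zero}):

\smallskip
{\it For every smooth projective $k$-variety $X$ of dimension $d$, the cokernel of
$$CH_1(X)\otimes\Z_\ell\to H^{2d-2}(X,\Z_\ell(d-1))$$
is torsion-free, and $CH_1(X)/\ell^n$ injects into $H^{2d-2}(X,\Z/\ell^n(d-1))$.

If $X$ is fibred over a curve, the generic fibre being a smooth complete intersection of dimension at least $3$, and if every fibre has a component of multiplicity prime to $\ell$, then the generic fibre has a zero-cycle of degree prime to $\ell$.}
\smallskip

Our starting point is the paper \cite{CTVG} of Colliot-Th\'el\`ene and Van Geel. They free a result on diophantine sets from Schinzel's hypothesis by using closed points of degree prime to a given prime in place of rational points. What allows this is the local-global principle for zero-cycles on pencils of Severi--Brauer varieties. Colliot-Th\'el\`ene \cite{CT99} conjectures such a principle for all smooth projective varieties over a global field. Over function fields it leads to the integral Tate conjecture for one-cycles. In dimension three the obstruction lies in $H^3_{\nr}$, and Colliot-Th\'el\`ene and Kahn \cite[Questions 5.3 and 5.4]{CTK} ask whether this group vanishes, over $k$ and over a finite field.

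Schoen \cite{Sch} proved the integral Tate conjecture for one-cycles over $k$, assuming the Tate conjecture for divisors on all surfaces over finite fields. The assumption is needed in his argument even when $X$ is a hypersurface in $\P^4$, where over an uncountable field Koll\'ar has given counterexamples (see \cite[\S2]{CTSz}). Under the same assumption, Colliot-Th\'el\`ene and Szamuely \cite{CTSz} deduced the above statement on zero-cycles. Scavia and Suzuki \cite{SS} have recently obtained vanishing theorems for $H^3_{\nr}$, again under forms of the Tate conjecture. The unconditional results concern special varieties, notably conic bundles over surfaces (Parimala and Suresh \cite{PS}) and separably rationally connected fibrations (Tian and Xu \cite{TX}).

The new idea of this article is to move the problem to \emph{elliptic} surfaces of analytic rank one, for which the Tate conjecture is a theorem of Qiu \cite{Qiu}, following work of R\"uck--Tipp and of Ulmer. View the threefold as a surface $S$ over the function field $F$ of a curve. A class $\xi$ killed by a cyclic extension of $F$ has the form $\chi\cup\delta$. We represent $\delta$ by a matrix on the product of $S$ and a nodal cubic. A matrix deforms without obstruction when the cubic is smoothed. This expresses $\xi$ in terms of a Brauer class on an elliptic curve (\S2). We then replace $F$ by a varying extension of degree prime to $\ell$, until the elliptic curve has analytic rank one and the Brauer class dies (\S3 and \S4).

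The way in which a prescribed class is made algebraic in \S3, through an orthogonal group of odd rank and Chebotarev's theorem, is Schoen's. The computation of monodromy by moments is Katz's method \cite{Ka04}. Degenerating elliptic curves were used by Gabber to produce nonzero unramified classes (see \cite{CT19}). They also occur in \cite{TX}, where the deformations come from very free rational curves.

We do not treat the prime $\ell=p$, nor descent from $k$ to a given finite field. The conjecture of \cite{CT99} over global fields is thus not settled here.

\medskip
{\bf Reminders and notation}

Unless finite, all fields contain $k$. We fix compatible roots of unity in $k$ and omit Tate twists when they play no role. We write $H^i(X)=H^i_{\text{\'et}}(X,\Z/\ell)$. For $a\in H^2(X)$, we denote by $[a]$ its image in $\Br X$.

For a field $\Phi$, \'etale motivic cohomology satisfies $H^2(\Phi,\Z(2))=K_2(\Phi)$ and $H^3(\Phi,\Z(2))=0$. The second equality is Hilbert's theorem 90 for $K_2$. The group $H^3(\Phi,\Z/\ell^n)$ is the $\ell^n$-torsion of $H^3(\Phi,\Q_\ell/\Z_\ell)$. These facts rest on \cite{MS}. For $X$ smooth there is the exact sequence \cite{BO}
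\begin{equation}\label{BO}
H^3(X,\Z/\ell^n)\to H^3_{\nr}(X,\Z/\ell^n)\to CH^2(X)/\ell^n\to H^4(X,\Z/\ell^n).
\end{equation}

An algebraic extension of the function field of a $k$-curve is a $C_1$ field. Over such a field the Brauer group and the $H^1$ of tori vanish, and norm maps are onto.

On a smooth projective $k$-variety of dimension at least $3$, a one-cycle becomes rationally equivalent to a cycle with smooth support after points are blown up. Indeed its pull-back is the strict transform plus a multiple of a general line in the exceptional divisor.

\section{Algebra}

In this section $F$ is an algebraic extension of the function field of a $k$-curve, and $S$ is a smooth, projective, geometrically connected $F$-surface with function field $\Phi$. We fix nonzero classes $\chi,\chi^*\in H^1(F)$, \emph{equal if $\ell$ is odd}. Let $K$ and $K^*$ be the corresponding cyclic extensions. Let $K'\supset K$ be cyclic of degree $\ell^2$ over $F$.

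Regard $\psi=\chi-\chi^*$ as a quadratic character, trivial if $\ell$ is odd, and let $F_1$ be its \'etale quadratic algebra. Put $\Phi_1=\Phi\otimes_FF_1$ and $\tilde K=K\otimes_FF_1$. The quotient of the permutation module $\Z[F_1]$ by the diagonal is $\Z(\psi)$, and $\Z(\psi)/\ell=\Z/\ell$. This gives a map $\nu:H^i(\Phi_1)\to H^i(\Phi)$. It is the difference of the two components if $\psi=0$, and the corestriction otherwise.

Let $E_0/F$ be a nodal Weierstrass cubic, with origin $o$, such that the preimage of the node in the normalization is $\Spec F_1$. Its loop defines a class $\lambda\in H^1(E_0)$. Choose a smooth point $y\in E_0(K)\setminus E_0(F)$. Put $\mathfrak y=\Nm_{K/F}((y)+(-y))$, a divisor equivalent to $2\ell\, o$, and $N=E_0\setminus\mathfrak y$.

Call a point of an $F$-scheme \emph{split} if its residue field contains $K$ or $K^*$. A subset is split if all its points are. An open subset of $S$ is \emph{large} if its complement is split.

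\begin{lem}\label{position}
Suppose $F$ perfect.

(i) Every split closed subset $Z$ of $S$ lies in a split ample divisor.

(ii) Every zero-cycle on $S_K$ is rationally equivalent to one whose support has split image in $S$.
\end{lem}

\begin{proof}
The conjugates of a general member of a linear system defined over a finite extension of $F$ are independent general members of the conjugate systems.

(i) Take a general, sufficiently ample divisor of $S_{K'}$ containing $Z_{K'}$. Its $\ell^2\geq4$ conjugates meet only along $Z_{K'}$. A non-split point of $S$ has a single preimage in $S_{K'}$. If it were in the image of the divisor, this preimage would lie on all the conjugates, which is impossible.

(ii) Put the given point on a smooth curve of $S_K$. There it is equivalent to a difference of two general very ample divisors, each disjoint from its conjugates. Conclude as in (i).
\end{proof}

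\begin{lem}\label{K1}
Suppose $F$ perfect. Let $F'\supset K$ be a finite extension of $F$, let $U\subset S$ be large and affine, and let $\gamma\in K_1(U_{F'})$ vanish at the generic point. After closed points of $S$ are blown up, $\gamma$ vanishes on $U'_{F'}$ for some large open set $U'$.
\end{lem}

\begin{proof}
Represent $\gamma$ by a morphism $g:U_{F'}\to SL_r$. Let $D\subset SL_r$ be the complement of the big Bruhat cell, and $D'\subset D$ the union of the cells of codimension at least $2$. On the big cell the tautological matrix is a product of elementary matrices. Its class therefore comes from $K_1(SL_r\text{ on }D)$.

Multiply $g$ by a general element of $SL_r(F')$; this does not change $\gamma$. By Kleiman's theorem \cite{Kl}, all intersections of distinct conjugates of $g^{-1}(D)$ and $g^{-1}(D')$ then have the expected dimension.

Let $z\in g^{-1}(D)$ lie over a non-split point $x\in U$. A geometric point above $x$ lies on $[\kappa(z):\kappa(x)]$ conjugates of $g^{-1}(D)$. This degree is at least $\ell$, and at least $\ell^2$ if $F'\supset K'$. So if $\ell$ is odd, or if $F'\supset K'$, there is no such $z$. It then suffices to remove the image of $g^{-1}(D)$.

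Now let $\ell=2$. There are finitely many such $z$. They are closed, and none is in $g^{-1}(D')$. As $D\setminus D'$ is regular, over the local ring of $z$ our class with supports is a product $f_z\cdot\gamma_z$. Here $f_z$ is a unit and $\gamma_z$ is a class in $K_0$ with supports.

Let $\Gamma\subset U$ be the image of $g^{-1}(D)$. Blow up above the non-split points of $\Gamma$ until its strict transform is regular there. The strict transform is then split, because its generic points are. Remove it, and call $U''$ the resulting large open set.

On $U''_{F'}$ the class $\gamma$ is supported on the exceptional fibres over the points $z$. By d\'evissage, $f_z$ acts on the $K$-theory with such supports through its value in $\kappa(z)^\times$. This value is a norm from $\kappa(z)\otimes_{F'}F'K'$. By the projection formula, $\gamma$ is the transfer of a generically trivial class in $K_1(U''_{F'K'})$. Make $U''$ affine by Lemma \ref{position}, and apply the case already treated to this class.
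\end{proof}

For $r\geq 2$, the group $H^3(SL_{r,k})\simeq\Z/\ell$ is generated by the suspension of the second Chern class. For a morphism $g$ to $SL_r$, let $c(g)$ be the pull-back of this generator.

\begin{prop}\label{matrix}
Suppose $F$ perfect. Let $\xi\in H^3_{\nr}(S,\Z/\ell)$ vanish over $K(S)$ and over $K^*(S)$. After closed points of $S$ are blown up, there exist $\delta\in H^2(\Phi)$, a split ample divisor $A$ with complement $U$, and a morphism $g$ from $U\times N$ to a special linear group, such that
$$\xi=\chi\cup\delta,\qquad c(g)|_{N_\Phi}=\pm\lambda\cup\delta .$$
\end{prop}

\begin{proof}
\emph{Step 1: decomposition of $\xi$.} Let $G=\Gal(KK^*/F)$ act on a circle. It acts by rotations if $\psi=0$. If $\psi\ne0$, the subgroups $H$ and $H^*$ fixing $K$ and $K^*$ act by reflections in two perpendicular axes. Cellular cochains give an exact sequence
\begin{equation}\label{circle}
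0\to\Z\to P\to\Z[G]\to\Z(\psi)\to0 .
\end{equation}
Here $P=\Z[G]$ in the first case and $P=\Z[G/H]\oplus\Z[G/H^*]$ in the second.

The class $\theta\in H^2(G,\Z(\psi))$ of \eqref{circle} is a nonzero multiple of the Bockstein of $\chi$. This is standard in the first case. In the second, $H^2(G,\Z(\psi))$ is killed by $2$ and the Bockstein of $\psi$ is zero, so the Bockstein of $\chi$ generates it. Moreover $\theta\neq0$, as one sees by restricting to the rotation, which acts freely.

Tensor \eqref{circle} with $\Z(2)$. The Bockstein embeds $H^3(\Phi)$ in $H^4(\Phi,\Z(2))$, and the image of $\xi$ dies in $H^4(\Phi,P(2))$. By Hilbert 90 it is the product of $\theta$ with an element of $H^2(\Phi,\Z(\psi)(2))$, and this element lifts to some $\delta_1\in K_2(\Phi_1)$. After scaling $\delta_1$,
$$\xi=\chi\cup\delta,\qquad\delta=\nu(\delta_1).$$
(For the biquadratic case, compare \cite{MT}.) Changing $\delta_1$ by a norm from $\Phi\otimes\tilde K$ does not change $\chi\cup\delta$.

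\emph{Step 2: residues.} Let $\rho_D\in(F_1\otimes F(D))^\times$ be the tame symbol of $\delta_1$ along a curve $D\subset S$. Since $\xi$ is unramified, $\theta\cup\rho_D=0$ in $\Br F(D)$. Tensor \eqref{circle} with $\G_m$ and use the classical Hilbert 90 for $P$. This gives
$$\rho_D=f_D\cdot\Nm_{\tilde K/F_1}(h_D),\qquad f_D\in F(D)^\times,\quad h_D\in(\tilde K\otimes F(D))^\times,$$
with $f_D=h_D=1$ for almost all $D$.

Consider the zero-cycle $z=\sum\dv(h_D)$ on $S_{\tilde K}$. As $\sum\dv(\rho_D)=0$, its norm to $S_{F_1}$ comes from $S$. Let $x\in S$ be a non-split closed point. Either $S_{\tilde K}$ has a single point above $x$, or $S_{\tilde K}$ and $S_{F_1}$ both have two. In the second case the two multiplicities in $z$ are equal, by the property of the norm. So the part of $z$ above non-split points comes from $S_K$.

By Lemma \ref{position}(ii) we may multiply the $h_D$ by functions on curves of $S_K$, and change the $f_D$ accordingly, so that this part disappears. There is then a large affine open set $U$ over which $\sum\dv(h_D)=0$ and $\sum\dv(f_D)=0$.

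\emph{Step 3: removing the norm.} Let $\mathcal M(U)$ be the category of coherent torsion sheaves on $U$. Localization gives $\partial:K_2(\Phi)\to K_1\mathcal M(U)$ and an exact sequence
$$\bigoplus_x\kappa(x)^\times\to K_1\mathcal M(U)\to\bigoplus_DF(D)^\times\to\bigoplus_x\Z,$$
and likewise over $F_1$ and $\tilde K$. Norms are onto at closed points. Hence
$$\partial\delta_1=f_{F_1}+\Nm(h),\qquad f\in K_1\mathcal M(U),\quad h\in K_1\mathcal M(U_{\tilde K}).$$
This is an identity in $K$-theory with supports, so it may be pulled back to a blow-up. By Lemma \ref{K1} we may assume that $h$ has trivial image in $K_1(U_{\tilde K})$. Then $h$ is a boundary. Changing $\delta_1$ by a norm, we obtain $\partial\delta_1=f_{F_1}$. By Lemma \ref{position}(i) we may take $U$ to be the complement of a split ample divisor.

Let $\mathcal R(U)$ be the homotopy fibre of the map of spectra $\mathbf K(U)\to\mathbf K(U_{F_1})$. The localization sequence for $\mathcal R$ now shows that the image of $\delta_1$ in $\pi_1\mathcal R(\Phi)$ lifts to $\pi_1\mathcal R(U)$.

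\emph{Step 4: the matrix.} Let $\tilde N$ be the normalization of $N$. Let $\mathcal P(U)$ be the homotopy fibre product of
$$\mathbf K(U\times\tilde N)\to\mathbf K(U_{F_1})\leftarrow\mathbf K(U).$$
There is an evident map $\mathcal R(U)\to\mathcal P(U)$. The map $K_1(U\times N)\to\pi_1\mathcal P(U)$ is onto. Indeed, for a Milnor square, excision is bijective on relative $K_0$ and surjective on relative $K_1$ \cite[II.2, III.2]{W}.

We thus get an invertible matrix $g$ on $U\times N$ whose class in $\pi_1\mathcal P(\Phi)$ is the Mayer--Vietoris boundary of $\delta_1$. It has trivial class on $U\times\tilde N$, so its determinant is $1$.

The \'etale Chern class $c_2$ is induced by a natural map of spaces \cite{Gi}, hence commutes with Mayer--Vietoris boundaries. On $K_1$ it sends $g$ to $\pm c(g)$. On $K_2$ of a field it is the opposite of the Galois symbol \cite[V.11]{W}. The \'etale Mayer--Vietoris boundary $H^2(\Phi_1)\to H^3(N_\Phi)$ is $\pm\lambda\cup\nu(\cdot)$. This gives the formula for $c(g)$.
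\end{proof}

For the rest of the section $F$ need not be perfect, but we assume that $\xi$, $\delta$, $A$ and $g$ as in the proposition are given over $F$. Let $r-2\geq2$ be the size of $g$.

Let $m_1$ be the norm of a general function on $U_K$, and $m_2$ a general function on $U$. Their common zeros form a nonempty, finite, \'etale, split subscheme of $U$. Form the $r\times(r-1)$ matrix
$$M_0=\begin{pmatrix}g&0\\0&m_1\\0&m_2\end{pmatrix}.$$

For a Weierstrass cubic $E$ over an $F$-scheme, put $\cH=\cO(iA)\boxtimes\cO(2\ell i\,o)$ on $S\times E$. On $U\times N$, trivialize $\cH$ by means of $A$ and $\mathfrak y$. Fix $i$ so large that $\cH^{\ell}$ is very ample and that the entries of $M_0$ extend to sections of $\cH^\ell$ on $S\times E_0$. \emph{The locus in $S\times E_0$ where $M_0$ has rank less than $r-1$ is split.}

Let $\G_m$ act by $\ell$-th powers on the space of $r\times(r-1)$ matrices over $k$. The degeneracy locus is irreducible of codimension $2$, and its class in $H^4(B\G_m)$ is zero, being a multiple of $\ell^2$. So on its complement there is a unique equivariant class of degree $3$ with residue $1$. It restricts to a generator of $H^3(SL_r)$.

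Hence any $r\times(r-1)$ matrix $M$ of sections of $\cH^\ell$ defines a class $c(M)\in H^3$ off its degeneracy locus. This class vanishes at every field-valued point, since elementary matrices join any matrix of maximal rank to a fixed one by a chain of affine lines. The same homotopy, applied to the last column, gives
\begin{equation}\label{cM}
c(M_0)|_{N_\Phi}=u\,\lambda\cup\delta,\qquad u\in(\Z/\ell)^\times .
\end{equation}

Let $E$ be an elliptic curve over an extension $F'$ of $F$, and $M$ such a matrix on $S\times E$. The equations $Mv=0$ define a subscheme $C\subset S\times E\times\P^{r-2}$, an intersection of $r$ very ample divisors. Call $M$ \emph{regular} if $C$ is a smooth curve, separable over $E$, which maps isomorphically onto the degeneracy locus of $M$. A general $M$ is regular.

For regular $M$, the degree of $C\to E$ is an integer $d_0$, divisible by $\ell$ and independent of $E$ and $M$. The curve $C$ is geometrically connected, and stays so after pull-back by a connected \'etale cover of $E$. Hence the kernel of the norm $\Pic^0_C\to E$ is an abelian variety.

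For $a\in H^2(E)$ and $M$ regular, define
$$I(a,M)=\pi_*(a\cup c(M))\in H^3(F'(S)),$$
where $\pi$ is the structure map of $E_{F'(S)}$.

\begin{lem}\label{invariant}
(i) If $[a]=0$ in $\Br E$, then $I(a,M)=0$.

(ii) If $[a]$ vanishes in $\Br C$, then $I(a,M)$ is unramified on $S_{F'}$.
\end{lem}

\begin{proof}
(i) The class $a$ is that of a divisor. So $I(a,M)$ is a sum of corestrictions of values of $c(M)$ at points, and these are zero.

(ii) Let $R$ be the local ring of $S_{F'}$ at a point of codimension one. By purity, the obstruction to extending $a\cup c(M)$ over $E_R$ is a multiple of the restriction of $a$ to $F'(C)$. This restriction is zero. Thus $I(a,M)$ comes from $H^3(R)$.
\end{proof}

\begin{prop}\label{degen}
Let $\mathcal E$ be a Weierstrass cubic over $F[[\ep]]$, with special fibre $E_0$ and smooth generic fibre $E$. Let $e$ be a rational point of $E$ of order $\ell$ which reduces to the node. Let $\eta\in H^1(E)$ be the corresponding class, trivial at $o$, and put $a=\chi\cup\eta$. Assume that $[a]$ vanishes over $K^*((\ep))$. Let $M$ be a matrix on $S\times\mathcal E$ which lifts $M_0$ and is regular over $F((\ep))$. Then:

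(i) In $H^3(\Phi((\ep)))$ one has $I(a,M)=u'\xi$, with $u'\in(\Z/\ell)^\times$.

(ii) The class $[a]$ vanishes in $\Br C$.

(iii) Every point of $E(F((\ep)))$ with smooth reduction is the norm of a divisor of degree zero on $C$.
\end{prop}

\begin{proof}
(i) Work over $\Phi[[\ep]]$, and let $\iota$ and $j$ be the inclusions of the special and generic fibres. By proper base change $\lambda$ extends to $\mathcal E$, and
$$H^3(E_{\Phi((\ep))})=H^3(E_{0,\Phi},\iota^*Rj_*\Z/\ell).$$
The class $c(M)$ is defined on $\mathcal E\setminus\mathfrak y$. By \eqref{cM}, the class $c(M)-u\lambda\cup\delta$ comes from cohomology with supports in $\mathfrak y$. By excision its product with $\chi$ is zero, since $\chi$ vanishes on the henselizations at the points of $\mathfrak y$. Hence
$$I(a,M)=\pm u\,\pi_*(\eta\cup\lambda)\cdot\chi\cup\delta .$$
Geometrically, $\lambda$ corresponds to a point of order $\ell$ with smooth reduction. Its Weil pairing with $e$ is nontrivial, so $\pi_*(\eta\cup\lambda)\neq0$.

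(ii) Let $\mathcal C$ be a regular projective model of $C$ which maps to $S\times\mathcal E$. Its special fibre maps into the degeneracy locus of $M_0$, so it is split. At a generic point of the special fibre, the henselization therefore contains $K$ or $K^*$, and $[a]$ vanishes over its fraction field. So $[a]$ lies in $\Br\mathcal C$ and vanishes at these generic points. It vanishes at the closed points as well, because $F$ is $C_1$.

Now $\Br\mathcal C$ injects into the Brauer group of the reduced special fibre. The latter injects into the product of the Brauer groups of the residue fields of its points \cite[\S1]{COP}. Thus $[a]=0$.

(iii) Let $x$ be a common zero of $m_1$ and $m_2$, with residue field $\kappa$. The scheme $Mv=0$ is \'etale over $\mathcal E$ along $\{x\}\times N$. So every point of $\mathcal E(\kappa[[\ep]])$ which reduces to a smooth point of $N$ lifts to $C$. Every $\kappa((\ep))$-point with smooth reduction is a difference of two such points.

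It remains to see that the norm from $\kappa((\ep))$ is onto on points with smooth reduction. The norm is a smooth morphism, and on the special fibres its kernel is a torus. We conclude by Hensel's lemma and the $C_1$ property.
\end{proof}

\section{Arithmetic}

Let $E$ be an elliptic curve with nonconstant $j$-invariant over a smooth irreducible $k$-variety $Z$ of dimension $d$. Let $\cV$ be its first $\ell$-adic cohomology sheaf, which is geometrically irreducible. Choose models over a finite field, and let $\F_q$ run through the finite extensions of that field. Let $\tau(x)$ be the trace of Frobenius on $\cV$ at $x\in Z(\F_q)$. We consider the condition
\begin{equation}\tag{N}
\sum_{x\in Z(\F_q)}\tau(x)=O(q^{d-1/2}).
\end{equation}
It is not affected by shrinking $Z$. By \cite{De} and duality, it says that $H^1(Z,\cV)$ has no part of weight $2$.

We shall use the following theorem of Qiu \cite{Qiu}, valid in every characteristic. \emph{If the $L$-function of an elliptic curve over a global function field has a simple zero at $s=1$, then the curve has rank one.}

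The standard Gaussian law is determined by its moments. We may therefore fix an even integer $m>4$ such that no probability measure on $\Z$ has the same moments of order less than $m$.

\begin{theo}\label{arith}
Let $B$ be a smooth projective $k$-surface and $B^\circ$ a dense open subset. Let $E/B^\circ$ be an elliptic curve with nonconstant $j$-invariant which satisfies {\rm(N)}, and let $a\in H^2(E)$. Let $\Lambda$ be a space of sections of a line bundle on $B$, and $L_s$ the zero locus of $s\in\Lambda$.

Suppose:

(i) For every algebraically closed field $\Omega$, the class $[a]$ vanishes on the fibre of $E$ over every point of $B^\circ(\Omega((w)))$.

(ii) Any $m$ points of $B^\circ$ impose independent conditions on $\Lambda$.

(iii) The geometric generic curve $L_s$ is integral, and on its normalization the conductor of $E$ has odd degree.

Then $[a]$ vanishes in $\Br E_{k(L_s)}$ for a Zariski dense set of $s\in\Lambda(k)$.
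\end{theo}

\begin{proof}
For $s$ in a dense open set $\Lambda^\circ$, let $V_s$ be the weight zero quotient of $H^1_c(L_s\cap B^\circ,\cV)(1)$. These spaces form a lisse sheaf $V$ with a nondegenerate symmetric form. The characteristic polynomial of Frobenius on $V_s$ gives the $L$-function of $E$ over $L_s$. By (iii) and the Grothendieck--Ogg--Shafarevich formula, $V$ has odd rank.

\emph{The monodromy is open.} For $s$ uniformly distributed in $\Lambda(\F_q)$, put
$$Z_q(s)=\sum_{x\in B^\circ(\F_q)}\bigl(\mathbf 1_{s(x)=0}-q^{-1}\bigr)\,\frac{\tau(x)}{q}.$$
By the trace formula and (N), for $s\in\Lambda^\circ(\F_q)$ the trace of Frobenius on $V_s$ is $-Z_q(s)+O(q^{-1/2})$.

The summands are centred and bounded by $2q^{-1/2}$. By (ii), any $m$ of them are independent. The sum of their variances is asymptotic to $q^{-3}\sum\tau(x)^2$, which tends to $1$ since $\cV$ is irreducible. So the moments of $Z_q$ of order at most $m$ tend to those of the standard Gaussian.

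Let $\Gamma\subset O(V)$ be the geometric monodromy group. By \cite{De}, the second and fourth moments give
$$\dim(V^{\otimes2})^\Gamma\leq1,\qquad\dim(V^{\otimes4})^\Gamma\leq3.$$
In particular $V$ is absolutely irreducible.

Suppose that $\Gamma$ is finite. Its centralizer in $O(V)$ is $\pm1$, so the arithmetic monodromy group is finite too. The traces of Frobenius, being rational, are then integers. A limit of the laws of the $Z_q$ is a measure on $\Z$ which contradicts the choice of $m$.

So $\Gamma$ is infinite. By Larsen's alternative \cite{Ka04}, an infinite reductive subgroup of $O(V)$ with fourth moment $3$ contains $SO(V)$. This applies to the Zariski closure of $\Gamma$. The Lie algebra of the $\ell$-adic group $\Gamma$ is then a nonzero ideal of the simple Lie algebra $\mathfrak{so}(V)$. Hence $\Gamma$ is open in $O(V)$.

\emph{Choice of a member.} After a generically finite base change, we have a smooth projective family of minimal elliptic surfaces $\mathcal S_s$ over the normalizations of the $L_s$. The monodromy is still open. Put $H=H^2(\mathcal S_s,\Z_\ell(1))$. Then $H\otimes\Q_\ell$ is the direct sum of $V$ and of the span of the zero section and the components of fibres.

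By (i) and purity, $[a]$ lies in the Brauer group of the geometric generic surface. The N\'eron--Severi group of this surface is torsion-free \cite{Sh}, hence so is its $H^3$ with coefficients in $\Z_\ell$. So $[a]$ is the image of a class $\bar a\in H/\ell$. After a further base change, $\bar a$ is defined on the whole family and lifts $[a]$ on every member. In particular it is invariant under monodromy.

Lift $\bar a$ to a vector $v\in H$ whose component $v'\in V$ is not isotropic. The orthogonal complement of $v'$ in $V$ has even dimension. So there are elements of $SO(V)$, arbitrarily close to $1$, which fix $v'$ and have $1$ as a simple eigenvalue. Choose one in the monodromy group.

Every element of $SO(V)$ has $1$ as an eigenvalue. Any element close enough to the chosen one therefore has $1$ as a simple eigenvalue, with an eigenvector $v''\in v'+\ell H$. By Chebotarev's theorem, in any dense open subset of the base there is a closed point $s$ with a Frobenius element of this kind.

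The $L$-function of $E$ over $L_s$ then has a simple zero at $1$. By Qiu's theorem, $v''$ lies in $\NS(\mathcal S_s)\otimes\Q_\ell$. Thus $v-v'+v''$ lies in
$$H\cap(\NS(\mathcal S_s)\otimes\Q_\ell)=\NS(\mathcal S_s)\otimes\Z_\ell .$$
It reduces to $\bar a$ modulo $\ell$. Hence $[a]$ vanishes on $\mathcal S_s$.
\end{proof}

\section{The theorem}

\begin{prop}\label{descent}
Let $T$ be a smooth projective $k$-curve with function field $F$. Let $S$ be a smooth, projective, geometrically connected $F$-surface. Let $\chi,\chi^*\in H^1(F)$ be nonzero, and equal if $\ell$ is odd. Suppose that at each point of $T$ one of them is unramified. If $\xi\in H^3_{\nr}(S,\Z/\ell)$ vanishes over $K(S)$ and over $K^*(S)$, then $\xi=0$.
\end{prop}

\begin{proof}
Restriction to an extension of degree prime to $\ell$ is injective. After a finite purely inseparable extension of $F$, we may thus assume that the data of Proposition \ref{matrix} are defined over $F$. We keep the notation of \S2.

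We shall construct a family of pairs $(a,M)$ for which $I(a,M)$ is unramified, which satisfies (N), and which degenerates as in Proposition \ref{degen}. The twist in Step 1 and the condition on norms in Step 2 are there to ensure (N).

\emph{Step 1: the elliptic curves.} Let $n=2+v_\ell(d_0)$. Let $Y$ be a component of the modular curve of full level $\ell^n$ over $k$, and $Y^+$ the union of $Y$ and one cusp. Over the completed local ring $k[[\ep]]$ at this cusp, the universal curve is the Tate curve with parameter $\ep^{\ell^n}$. Let $e$ be the section of order $\ell$ given there by $\ep^{\ell^{n-1}}$.

Let $\Delta_0$ be a smooth projective $k$-curve with an involution $\sigma$ without fixed points. We define a smooth projective $k$-variety $\cG$, a connected \'etale double cover of $\cG$ with character $\varphi$, and a class $\chi'$, as follows.

If $\ell=2$, the cover is $\Delta_0\to\cG=\Delta_0/\sigma$, and $\chi'=\chi$.

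If $\ell$ is odd, then $\chi\in H^1(T)$. Let $\cG$ be the quotient of $T\times T\times\Delta_0$ by $(t,t',x)\mapsto(t',t,\sigma x)$. The class $\mathrm{pr}_1^*\chi-\mathrm{pr}_2^*\chi$ descends to $\chi'\in H^1(\cG,\Z/\ell(\varphi))$.

In both cases there is a point $\gamma_0\in\cG(F)$ at which $\varphi$ is trivial and $\chi'=\chi$. For $\ell$ odd, take $t$ generic and $t'$, $x$ constant.

On $(\cG\times Y^+)_F$, let $E$ be the quadratic twist by $\varphi+\psi$ of the universal Weierstrass cubic. We may take $E_0$ to be its fibre at $\gamma_0$ and the cusp. Over $Y$, the section $e$ defines $\eta\in H^1(E,\Z/\ell(\varphi))$, trivial along $o$. Put $a=\chi'\cup\eta\in H^2(E)$.

Over a field, $[a]$ vanishes if and only if the image $\chi'\cdot e$ of $\chi'$ in the Weil--Ch\^atelet group of $E$ does. We note:
\begin{itemize}
\item[$(*)$] If $\ell=2$, then $[a]$ vanishes over any field over which $\varphi$ and $\chi^*$ vanish.
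\end{itemize}
Indeed $E$ is then the twist by $\chi$ of a curve on which $e$ is twice a rational point. The coboundary of that point on the twist is $\chi\cdot e$.

It follows that $a$ satisfies hypothesis (i) of Theorem \ref{arith}. For an $\Omega((w))$-point of $T\times\cG$ extends to $\Omega[[w]]$, so $\varphi$ vanishes on it, and so does $\chi'$ or $\chi^*$.

\emph{Step 2: the parameter space.} Let $\mathcal B^+\to(\cG\times Y^+)_F$ be the vector bundle of $r\times(r-1)$ matrices of sections of $\cH^\ell$ on $S\times E$. Let $\mathcal B$ be the open set of regular matrices over $Y$, and $C\to\mathcal B$ the universal curve.

The class $a$ is a cup product of two torsors, and so defines a $\mu_\ell$-gerbe on $E$. Consider line bundles on $C$ twisted by this gerbe. Over a field, one exists if and only if $[a]$ vanishes on $C$. As $\ell$ divides $d_0$, the norm of a twisted line bundle is an ordinary line bundle on $E$.

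Put $\ep_1=\ep^{\ell^{n-2}}$. At $\gamma_0$ and near the cusp, $E$ and $a$ are defined over $F((\ep_1))$. Choose a regular lift $M_1$ of $M_0$ over $F[[\ep_1]]$. By $(*)$, Proposition \ref{degen} applies. By its part (ii), the curve of $M_1$ carries a twisted line bundle $\cL$. Write
$$\Nm\cL=\cO(b\cdot o+e_1),\qquad b\in\Z,\quad e_1\in E(F((\ep_1))).$$
By part (iii), we may change $e_1$ by any point with smooth reduction.

If $\psi\neq0$, the rational points of the component group are killed by $2$, and we may take $e_1\in\{o,e\}$. If $\psi=0$, we may take $e_1$ to be a power of $\ep_1$ on the Tate curve. Over $F((\ep))$ we then have $e_1=d_0e_2$. Tensoring $\cL$ with the pull-back of $\cO(o-e_2)$ reduces to $e_1=o$. In all cases $\Nm\cL$ is now the restriction of a line bundle $\mathcal N$ defined on all of $E/\mathcal B$.

Let $W$ be the fibre over $\mathcal N$ of the norm map, in the twisted relative Picard scheme of $C/\mathcal B$. It is a torsor under the abelian scheme $\ker(\Pic^0_C\to E)$. The obstruction to representing a point of $W$ by a twisted line bundle is a Brauer class on $W$. Let $\cQ$ be a Severi--Brauer scheme for this class, over an affine open set containing the point $(M_1,\cL)$.

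The variety $\cQ$ is smooth over $Y_F$ and geometrically irreducible. It has an $F((\ep))$-point above $M_1$. At each of its field-valued points, $[a]$ vanishes on $C$.

\emph{Step 3: condition {\rm(N)}.} Spread everything out over an open subset $T^\circ$ of $T$, so that $W$ and $\cQ$ become $k$-varieties. We claim that $E/W$ satisfies (N). The same then holds for $E/\cQ$.

Let $z=(t,\gamma,y)$ be an $\F_q$-point of $T^\circ\times\cG\times Y$. By Lang's theorem and the Weil bounds, the fibre of $W$ over a regular matrix above $z$ has
$$q^{d_1}\Bigl(\frac{\#C(\F_q)+\tau(z)}{q}+O(q^{-1})\Bigr)$$
points, where $d_1$ is its dimension.

As the matrix varies, a given point of $S_t\times E_z\times\P^{r-2}$ lies on $C$ with probability $q^{-r}$. The mean of $\#C(\F_q)$ is therefore
$$q^{-1}\#S_t(\F_q)-\tau(z)+O(1).$$
Discarding the matrices which are not regular changes this by $O(1)$, because the incidence variety is irreducible. The terms $\tau(z)$ cancel. So the fibre of $W$ over $z$, of dimension $d_2$, has $q^{d_2}(q^{-2}\#S_t(\F_q)+O(q^{-1}))$ points.

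Finally $\tau(z)=\psi(t)\varphi(\gamma)\tau(y)$, the characters being read as signs. The mean of $\varphi$ on $\cG(\F_q)$ is $O(q^{-1/2})$, and the mean of $\tau$ on $Y(\F_q)$ is $O(1)$. Thus the mean of $\tau$ on $W(\F_q)$ is $O(q^{-1/2})$, as claimed.

\emph{Step 4: a surface in $\cQ$.} Take an affine model of $\cQ$ over the local ring of $Y^+_F$ at the cusp, which maps to $\mathcal B^+$ and to which our $F((\ep))$-point extends. Apply N\'eron's smoothening \cite[3.1, 3.6]{BLR}. We obtain a smooth affine $F$-variety $\cQ^+\to\mathcal B^+$ whose part over $Y$ is a dense open subset of $\cQ$. It has an $F$-point $t_0$ above $M_0$.

Spread out over an open subset of $T$, so that $t_0$ becomes a section $T_0$. Choose a finite-dimensional space of functions which generates the ideal of $T_0$ and embeds $\cQ^+\setminus T_0$ in a projective space. General members of this space cut out a surface which contains $T_0$ and is smooth at its generic point. The part $B^\circ$ of this surface over $Y$ is dense, smooth and irreducible.

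For a lisse sheaf on a smooth locally closed subvariety of projective space of dimension $d$, restriction to a general hyperplane section is bijective on $H^i$ for $i<d-1$. This is Deligne's weak Lefschetz theorem \cite[Appendix]{Ka93}. Hence $E/B^\circ$ satisfies (N).

Let $B$ be a smooth projective compactification of $B^\circ$ which contains the section $T_0$ and maps to $T$, to $\cG$ and to the completed modular curve. Let $\Delta$ be the union of the components of $B\setminus B^\circ$, other than $T_0$, which dominate $T$. After blowing up we may assume that $\Delta$ is smooth.

\emph{Step 5: the linear system.} Let $A'$ be a sufficiently ample effective divisor on $B$ with no component in $B\setminus B^\circ$. Put $D=T_0+\ell A'$, and let $s_D$ and $s_\Delta$ be the sections defining $D$ and $\Delta$. Let $\mathfrak b$ be the subscheme of length $2$ of $T_0$ at a general point. Consider
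$$\Lambda=k s_D+s_\Delta H^0(\cO(D-\Delta)),\qquad\Lambda'=ks_D+s_\Delta H^0(\mathcal I_{\mathfrak b}(D-\Delta)).$$
Both satisfy hypothesis (ii) of Theorem \ref{arith}, and their general members are smooth and connected. We claim that one of them satisfies (iii).

On a member, the conductor exponent of $E$ is $1$ at the points which map to a cusp and at which $\psi$ is unramified. It is $0$ or $2$ at all other points; recall that $p$ is odd if $\psi\neq0$. Along $\Delta$ the two systems have the same base ideal $(s_D,s_\Delta)$. At the base points on $\Delta$, their general members therefore have the same intersection multiplicities with each boundary curve and each fibre over $T$.

Elsewhere they meet the boundary transversally, with one exception: the members of $\Lambda'$ are simply tangent to $T_0$ at $\mathfrak b$. So a general member of $\Lambda'$ has exactly one multiplicative place fewer than a general member of $\Lambda$. This proves the claim.

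By Theorem \ref{arith} there is a section $s$ of one of the two systems, not divisible by $s_\Delta$ if $\Delta\ne\emptyset$, such that $L_s$ is integral, meets $B^\circ$, and $[a]$ vanishes on $E_{k(L_s)}$.

\emph{Step 6: reciprocity.} Let $\mathcal T$ be the generic fibre of $B\to T$, a regular projective $F$-curve. Let $t_1\in\mathcal T$ be the generic point of $L_s$. On $\mathcal T$ the function $h=s/s_D$ has divisor $t_1-t_0-\ell A'$. At the points of $\Delta$ its value lies in $k^\times$.

Let $I=I(a,M)\in H^3(\Phi(\mathcal T))$ be the invariant at the generic point of $B$. We compute the residues of $I\cup(h)$ on the curve $\mathcal T_\Phi$.

At a closed point lying over the generic point of $\mathcal T$, the function $h$ is a unit, and $I$ is unramified by Lemma \ref{invariant}(ii). The residue is zero.

At a point of $\Delta$, the function $h$ is an $\ell$-th power in the completion. The residue is zero.

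At a closed point of $\mathcal T\cap B^\circ$, the class $I$ is unramified, and its value is the invariant of the corresponding pair $(a,M)$. The residue is zero at $t_1$ by Lemma \ref{invariant}(i). It is zero at the other points because the order of $h$ there is divisible by $\ell$.

The completion of $\mathcal T$ at $t_0$ is a field of Laurent series over $F$. Over it, $\varphi$ is trivial, $\chi'=\chi$, and $M$ lifts $M_0$. By Proposition \ref{degen}(i), the residue at $t_0$ is $\pm u'\xi$.

The sum of the corestrictions of the residues is zero. Hence $\xi=0$.
\end{proof}

\begin{lem}\label{pencil}
Let $X$ be a smooth projective threefold over $k$ and $\xi\in H^3_{\nr}(X,\Z/\ell)$. After blowing up, there is a morphism $X\to T=\P^1$, with smooth geometrically connected generic fibre $S/F$, such that:

(i) The class $\xi$ vanishes over $F_v(S)$ for every henselization $F_v$ of $F$.

(ii) If $\ell$ is odd, $\xi$ vanishes over $F'(S)$ for some finite normal extension $F'/F$ all of whose inertia groups are $2$-groups.
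\end{lem}

\begin{proof}
After blowing up points, the image of $\xi$ in $CH^2(X)/\ell$ is supported on a smooth curve $Z$. By \eqref{BO}, $\xi$ comes from a class $\zeta\in H^3(X\setminus Z)$. Choose a general Lefschetz pencil and blow up its base curve. The fibres $S_t$ meet $Z$ in finite sets which contain none of their singular points.

For each $t$, a general sufficiently ample surface containing $Z$ cuts $S_t$ transversally, along a smooth curve in the smooth locus of $S_t$. One such surface works for all but finitely many $t$, and a second one works for the remaining $t$. Let $(V_w)_{w\in\P^1}$ be the pencil they span.

We obtain a family of affine surfaces $U_{t,w}=S_t\setminus V_w$ over an open subset of $T\times\P^1$ which meets every line $\{t\}\times\P^1$. It is the complement of a smooth relative divisor, contained in the smooth locus of a proper family. So its cohomology commutes with base change. As $H^3$ of an affine surface over a separably closed field is zero, $\zeta$ vanishes on the pull-back of this family to any strictly henselian local scheme. This proves (i).

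Over the generic point of $T\times\P^1$, the class $\zeta$ defines a torsor under the finite group $H^2$ of the geometric fibre. Consider the Galois splitting field of this torsor. By what precedes, the inertia group along a line $\{t\}\times\P^1$ fixes a point of the torsor. By the Picard--Lefschetz formula \cite[XV]{SGA7}, it acts on $H^2$ trivially or through one reflection. So its image in the Galois group has order at most $2$.

Let $\Sigma$ be the normalization of $T\times\P^1$ in the splitting field. If we first make a suitable purely inseparable base change on $T$, the generic fibre of $\Sigma\to T$ is smooth. The inertia groups are unchanged. So all components of all fibres of $\Sigma\to T$ have multiplicity at most $2$.

Let $T'\subset\Sigma$ be a general, sufficiently ample curve. It meets the finitely many non-smooth fibres transversally to their reductions. It has no triple contact with a smooth fibre, this being three conditions at a point moving on a surface. So all ramification indices of $T'\to T$ are at most $2$, and the inertia groups of its Galois closure are $2$-groups.

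The field $k(T')$ has cohomological dimension one. Over it, $H^3$ of the affine surface is the Galois $H^1$ of the geometric $H^2$. The torsor is trivial over $k(T')$. Hence $\zeta$ vanishes on this affine surface, and $\xi$ vanishes over $k(T')(S)$.
\end{proof}

We can now prove the main theorem.

\begin{theo}\label{main}
Let $X$ be a smooth projective threefold over $\overline{\F}_p$, and let $\ell\neq p$ be a prime. Then $H^3_{\nr}(X,\Q_\ell/\Z_\ell(2))=0$, and $H^3_{\nr}(X,\Z/\ell^n)=0$ for all $n$.
\end{theo}

\begin{proof}
It suffices to treat the coefficients $\Z/\ell$. Suppose that $\xi\in H^3_{\nr}(X,\Z/\ell)$ is nonzero, and take $S/F$ as in Lemma \ref{pencil}. By Zorn's lemma there is an algebraic extension $\Omega/F$, maximal among those for which $\xi$ is nonzero over $\Omega(S)$. The field $\Omega$ is perfect, and its absolute Galois group $G_\Omega$ is a pro-$\ell$-group. This group is nontrivial, since $\overline F(S)$ has cohomological dimension $2$.

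We claim that there are classes $\chi$ and $\chi^*$ over a finite subextension $F_0$ of $\Omega$ which remain nonzero over $\Omega$, are equal if $\ell$ is odd, and have no ramified place in common.

Let us grant this. By maximality, $\xi$ dies over both cyclic extensions of $\Omega$. After $F_0$ is enlarged, it dies over both cyclic extensions of $F_0$. Proposition \ref{descent} then gives $\xi=0$ over $F_0(S)$, a contradiction.

Suppose $\ell$ is odd, and let $F'$ be as in Lemma \ref{pencil}(ii). Then $\Gal(\Omega F'/\Omega)$ is a nontrivial $\ell$-group. For $F_0$ large, $F_0F'/F_0$ is Galois with this group. Its inertia groups are both $\ell$-groups and $2$-groups, so it is unramified. Any character of order $\ell$ of this group will do.

Suppose $\ell=2$. Assume first that at most one place of $\Omega$ has a nontrivial inertia group. By Lemma \ref{pencil}(i), $\Omega$ contains no henselization of $F$, so this group is a proper subgroup of $G_\Omega$. It lies in a subgroup of index $2$. The corresponding character is unramified everywhere, and by compactness it is so over some $F_0$. We take it for $\chi=\chi^*$.

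Assume now that two places $w_1$ and $w_2$ have nontrivial inertia groups. Their value groups are not $2$-divisible. Choose $F_0$ over which they induce distinct places $v_1$ and $v_2$, and above which their ramification indices are odd.

If all finite subextensions of $\Omega/F_0$ have odd degree, take any two nonzero quadratic characters of $F_0$ with disjoint ramification. Otherwise pass to a subextension of even degree. There the pull-back of $v_i$ is a divisor of even degree, hence is congruent modulo $2$ to the divisor of a function $f_i$. The function $f_i$ has odd valuation at $w_i$, so it is not a square in $\Omega$. The characters of $f_1$ and $f_2$ have no ramified place in common. This proves the claim, and the theorem.
\end{proof}

\section{Consequences for one-cycles and zero-cycles}

\begin{cor}\label{cycles}
Let $X$ be a smooth projective variety of dimension $d$ over $k$.

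(i) For all $n$, the map $CH_1(X)/\ell^n\to H^{2d-2}(X,\Z/\ell^n(d-1))$ is injective. In particular $CH_1(X)/\ell^n$ is finite.

(ii) The cokernel of $CH_1(X)\otimes\Z_\ell\to H^{2d-2}(X,\Z_\ell(d-1))$ is torsion-free.
\end{cor}

\begin{proof}
For $d\leq2$ this follows from the Kummer sequence. For $d=3$, statement (i) follows from Theorem \ref{main} and \eqref{BO}. The torsion of the cokernel in (ii) is a quotient of $H^3_{\nr}(X,\Q_\ell/\Z_\ell(2))$ by \cite[Th\'eor\`eme 2.2]{CTK}, so it is zero.

Let $d>3$. Each statement concerns one given cycle: a cycle whose class is zero modulo $\ell^n$, or a cycle whose class is divisible by $\ell$. After blowing up points, we may assume that its support is smooth. It then lies on a smooth threefold $X'$ which is a complete intersection of ample divisors \cite{AK}. By the weak Lefschetz theorem, the Gysin map from $H^4(X')$ to $H^{2d-2}(X)$ is bijective, with coefficients in $\Z/\ell^n$ or in $\Z_\ell$. We are reduced to $X'$.
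\end{proof}

Call a cohomology class a Tate class if it is fixed by an open subgroup of the Galois group of a finite field of definition.

\begin{cor}\label{tate}
Suppose that the Tate classes in $H^2(X,\Q_\ell(1))$ are spanned by divisors. Then every Tate class in $H^{2d-2}(X,\Z_\ell(d-1))$ comes from $CH_1(X)\otimes\Z_\ell$.

This applies to abelian varieties and to smooth complete intersections of dimension at least $3$. In particular, every such complete intersection contains a curve of degree prime to $\ell$.
\end{cor}

\begin{proof}
By the hard Lefschetz theorem, every Tate class of degree $2d-2$ has an algebraic multiple. Apply Corollary \ref{cycles}(ii). The hypothesis holds for abelian varieties by Tate's theorem, and for complete intersections by the weak Lefschetz theorem.
\end{proof}

The next deduction is that of \cite{CTSz}, where the Tate conjecture for surfaces was assumed.

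\begin{cor}\label{zero}
Let $X$ be a smooth projective $k$-variety with a morphism onto a smooth projective curve $T$, whose generic fibre $V$ is smooth and geometrically integral. Suppose that, over a separable closure of $k(T)$, the Picard group of $V$ is torsion-free and the $\ell$-primary part of its Brauer group is finite. If every fibre has a component of multiplicity prime to $\ell$, then $V$ has a zero-cycle of degree prime to $\ell$.

In particular, if $V$ is a complete intersection of dimension at least $3$ and of degree prime to $p$, and if every fibre has a component of multiplicity one, then $V$ has a zero-cycle of degree one.
\end{cor}

\begin{proof}
As $\Br k(T)=0$, the hypotheses imply that the $\ell$-primary part of $\Br V$ is finite. So is that of its subgroup $\Br X$. Hence $H^2(X,\Z_\ell(1))=\NS(X)\otimes\Z_\ell$. By hard Lefschetz and Corollary \ref{cycles}(ii), the cycle map on one-cycles is onto.

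Suppose that all closed points of $V$ have degree divisible by $\ell$. By Poincar\'e duality, a fibre is numerically equivalent to $\ell D$ for some divisor $D$. The restriction of $D$ to $V$ is numerically trivial, hence trivial. We may thus take $D$ to be vertical. By Zariski's lemma, $D=\sum r_tX_t$ with $r_t\in\Q$. The hypothesis on multiplicities shows that each $r_t$ is $\ell$-integral. This contradicts $\sum r_t=1/\ell$.
\end{proof}

\end{document}
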